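# A sharp viscosity threshold for the energy-supercritical defocusing viscous wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing equation $u_{tt}-\Delta u+2\mu\sqrt{-\Delta}\,u_t+f(u)=0$ on $\mathbb R^d$. For $\mu\ge 1/\sqrt2$ we prove large-data global regularity in every dimension, with no restriction on the growth of $f$. This threshold is sharp: for every $0<\mu<1/\sqrt2$ and all large $d$, we construct real solutions that blow up from smooth compactly supported data. For the Kuan–Čanić equation, where $\mu=1/2$, global regularity holds for every power in dimensions $d\le4$. Every positive viscosity gives global regularity for a range of energy-supercritical powers.

## 1. Introduction

Let $D=\sqrt{-\Delta}$ and $\mu>0$. We consider real solutions of

$$u_{tt}-\Delta u+2\mu Du_t+f(u)=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),\qquad x\in\mathbb R^d,\ d\ge2. \tag{1}$$

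Kuan and Čanić [1] derived (1), for $d=2$, as a model of a membrane coupled to a Stokes fluid. They took $\mu=1/2$ and $f(u)=u^p$. They asked by how much the viscosity regularizes the problem, and how it competes with the nonlinearity.

The viscous term scales like the wave operator. Hence, for $f(u)=|u|^{p-1}u$, the energy is supercritical when $(d-2)(p-1)>4$, as it is for $\mu=0$. The basic question in that range is whether viscosity prevents singularities.

### Previous results

*Rough data.* Norm inflation below the scaling regularity was proved in [1] and extended by de Roubin and Okamoto [2]. For the quintic equation on $\mathbb R^2$ with randomized $H^s$ data, [1] gives local solutions for $s>-1/6$. Kuan, Oh and Čanić [3] obtained global solutions for $s>-1/5$. These existence results are energy-subcritical.

*Large data.* The best result I know for (1) is that of Savostianov and Zelik [4], who treated the energy-critical quintic case in three-dimensional bounded domains and on the torus. See [5] for unbounded domains. They expected quintic growth to be critical. They also noted that no example of blow-up was known, and that a further Lyapunov functional preventing blow-up had not been excluded. Supercritical results are known for the stronger damping $(-\Delta)^\theta u_t$ with $\theta>1/2$, in the range $p<(d+4\theta)/(d-4\theta)_+$; see [6, 7]. At $\theta=1/2$ this range is subcritical.

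*No viscosity.* For $\mu=0$, real solutions can blow up. Cadiot, Ionescu and Palasek [8] proved this with computer assistance for $(d,p)=(9,3),(7,5),(6,7)$, and for the same powers in higher dimensions. Shao, Wei and Zhang [9] proved it for $d\ge4$ and large odd $p$.

### New results

Throughout, we assume

$$f\in C^1(\mathbb R),\qquad f(0)=0,\qquad \inf f'>-\infty .$$

Put $\mathcal W^k=\bigcap_{2\le q<\infty}W^{k,q}(\mathbb R^d)$. Data in $\mathcal W^2\times\mathcal W^1$ generate a unique maximal *strong solution*, with $\partial_t^ju\in C([0,T_*);\mathcal W^{2-j})$ for $j=0,1,2$. It is $C^\infty$ if $f$ is smooth and the data are Schwartz. We say that *global regularity holds* if $T_*=\infty$ for all data in $\mathcal W^2\times\mathcal W^1$.

Define

$$\vartheta_d(\tau)=\int_0^\infty\frac{1-e^{-(d-2)t}}{2\cosh(t/2)}\,\frac{\sin\tau t}{t}\,dt,\qquad \mu_d=\sin\Big(\sup_{\tau\in\mathbb R}|\vartheta_d(\tau)|\Big).$$

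We will show that

$$0=\mu_2<\mu_3<\mu_4=\tfrac12<\mu_5<\dots<\tfrac1{\sqrt2},\qquad \mu_d\to\tfrac1{\sqrt2}. \tag{2}$$

Numerically, $\mu_3\approx0.39$.

**Theorem 1 (global regularity).** *Global regularity holds for (1) in each of the following cases.*

*(a) $\mu>\mu_d$, with no growth condition on $f$. This includes $\mu\ge1/\sqrt2$ in every dimension.*

*(b) $\mu=\mu_d$, and $f$ has polynomial growth.*

*(c) $0<\mu<1/\sqrt2$, and $|f(u)|\le C(1+|u|)^p$ for some $p>1$ with*
$$(d-2)(p-1)\big(1-2\mu\sqrt{1-\mu^2}\big)<4 .$$

For $\mu=1/2$ this covers arbitrary growth when $d\le3$, and every power when $d=4$. In higher dimensions it covers $(d-2)(p-1)<16+8\sqrt3$. So the viscosity of [1] prevents the blow-up of [9] in dimension four, and that of [8] for the three pairs listed above.

For the converse, fix $p>1$ and $c_\pm>0$, and put

$$a=\frac2{p-1},\qquad f_0(u)=\begin{cases}c_+u^p,&u\ge0,\\-c_-|u|^p,&u<0.\end{cases}$$

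Assume that $f_0$ is not a polynomial. That is, either $p$ is not an odd integer, or $c_+\ne c_-$. We write $C_0$ for the continuous functions vanishing at infinity.

**Theorem 2 (blow-up).** *Let $0<\mu<1/\sqrt2$. There is $d_0=d_0(\mu,f_0)$ such that the following hold for all $d\ge d_0$.*

*(i) There is a nonzero radial $U\in C_0(\mathbb R^d)$ such that $(1-t)^{-a}U(x/(1-t))$ solves (1) with $f=f_0$.*

*(ii) Suppose $|f'(u)-f_0'(u)|\le C(1+|u|)^{p-1-\eta}$ for some $\eta\in(0,p-1]$. Then there are radial $u_0,u_1\in C_c^\infty(\mathbb R^d)$ whose solution has finite lifespan $T$, and*
$$\lim_{t\uparrow T}\big\|(T-t)^a\,u\big(t,(T-t)\,\cdot\,\big)-U\big\|_{L^\infty}=0 .$$

**Corollary 3 (sharp threshold).** *Let $f(u)$ be $|u|^{p-1}u$ or $(1+u^2)^{(p-1)/2}u$, where $p>1$ is not an odd integer. Alternatively, let $f(u)=u^p(1+\varepsilon\tanh u)$, with $p\ge3$ odd and $0<\varepsilon<1$. Then global regularity holds for (1) in every dimension if and only if $\mu\ge1/\sqrt2$.*

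The last two nonlinearities are real-analytic, so the corresponding solutions are $C^\infty$ until they blow up.

Theorem 1 also extends the random data theory of [1, 3] to supercritical powers.

**Corollary 4.** *Let $f(u)=|u|^{p-1}u$, with $(d,\mu,p)$ covered by Theorem 1, and let $s>-1/p$. The real Gaussian Wiener randomization (see [3]) of any data in $H^s\times H^{s-1}$ almost surely generates a unique global solution in $L^p_{\rm loc}([0,\infty);L^\infty)$. This solution is strong for $t>0$.*

**What is not proved.** Theorem 2 excludes the exact odd power $u^p$, although it covers arbitrarily small perturbations of it. The dimension $d_0$ is not explicit. I do not claim that $\mu_d$ is optimal in a fixed dimension.

### The ideas

The linear operator in (1) factors as

$$(\partial_t+b_-D)(\partial_t+b_+D),\qquad b_\pm=\mu\pm\sqrt{\mu^2-1}.$$

For nondecreasing $f=F'$, we show that

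$$\int\frac{\frac12|u_t+b_+Du|^2+F(u)}{|x-x_0|^{\gamma}}\,dx$$

decreases whenever $b_-D$ is accretive in $L^2(|x|^{-\gamma}dx)$. This quantity scales like $\dot H^{1+\gamma/2}$, so at $\gamma=d-2$ it is subcritical for every power. For that weight $-\Delta$ is accretive. By Kato's theorem [10], one then expects its square root to have numerical range in $|\arg|\le\pi/4$. The condition $\mu\ge1/\sqrt2$ says exactly that $|\arg b_\pm|\le\pi/4$.

When $\mu<1/\sqrt2$, the fundamental solution instead amplifies oscillations near one sphere by a factor exponential in $d$. The self-similar problem then essentially reduces to two real equations. We solve them by placing a zero of the profile near that sphere.

Several ingredients are borrowed. The factorization and the unweighted multiplier $Du$ appear in [4]. The convexity inequality is that of Córdoba and Córdoba [11]. Weighted positivity of fractional Laplacians was studied by Eilertsen [12], following Maz'ya, and the Mellin diagonalization is the one used for Hardy inequalities [13]. Section 6 follows the standard Lyapunov–Perron scheme.

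## 2. Local theory

Put $n=(d-1)/2$. For $\operatorname{Re}\zeta>0$, the operators $e^{-\zeta D}$ and $D^{-1}e^{-\zeta D}$ have kernels

$$P_\zeta(x)=\frac{c_d\,\zeta}{(\zeta^2+|x|^2)^{n+1}}\qquad\text{and}\qquad \frac{\kappa}{|S^{d-1}|}\,(\zeta^2+|x|^2)^{-n},\qquad \kappa=\frac{\Gamma(n)}{\sqrt\pi\,\Gamma(n+\frac12)} . \tag{3}$$

We have $\operatorname{Re}b_\pm>0$ and $|P_{tb_\pm}|\le CP_t$. The fundamental solution is

$$K_t=t\int_0^1e^{-t(\theta b_++(1-\theta)b_-)D}\,d\theta .$$

Its kernel is real, satisfies $K_t(x)=t^{1-d}K_1(x/t)$, and has integrable gradient. The kernel of $\partial_t^jD^kK_t$ has $L^1$ norm $C_{jk}t^{1-j-k}$. Solutions are understood through Duhamel's formula

$$u(t)=(\partial_tK_t+2\mu DK_t)u_0+K_tu_1-\int_0^tK_{t-s}f(u(s))\,ds. \tag{4}$$

The first operator on the right is an approximate identity. By contraction, data in $C_0\times C_0$ give a unique maximal solution $u\in C([0,T_*);C_0)$. For $t>0$ we also have $u_t(t)\in C_0$, so the solution can be restarted. If $T_*<\infty$ and $u$ were bounded, then differentiating (4) would bound $u_t$ near $T_*$, and the solution would extend. Thus

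$$T_*<\infty\quad\Longrightarrow\quad \sup_{t<T_*}\|u(t)\|_\infty=\infty. \tag{5}$$

Now take data in $\mathcal W^2\times\mathcal W^1$ and $T<T_*$. Gronwall's inequality, applied to (4) and its difference quotients, gives $u\in C([0,T];\mathcal W^1)$. Hence $f(u)\in C([0,T];\mathcal W^1)$. The operators $DK_t$ and $\partial_tK_t$ are uniformly bounded and strongly continuous on $L^q$, and $\|Dv\|_q\asymp\|\nabla v\|_q$. So (4) gains one derivative, and $u$ is a strong solution. For smooth $f$ and Schwartz data, the argument can be iterated.

## 3. The numerical range of $D$ with a power weight

For $0\le\gamma<d-1$, put $\alpha=(d-1-\gamma)/2$ and $\beta=(d-1+\gamma)/2$. For $l=0,1,2,\dots$, define

$$\theta_l(\tau)=\int_0^\infty\frac{e^{-(l+\alpha)t}-e^{-(l+\beta)t}}{1+e^{-t}}\,\frac{\sin\tau t}{t}\,dt,\qquad \Theta_d(\gamma)=\sup_{l,\tau}|\theta_l(\tau)| .$$

**Lemma 5.** *Suppose $\Theta_d(\gamma)<\pi/2$. For every complex-valued $z\in\mathcal W^1$, the number $\int|x|^{-\gamma}\,\bar z\,Dz\,dx$ lies in the closed sector $|\arg|\le\Theta_d(\gamma)$.*

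*Proof.* The form is continuous on $W^{1,2}\cap W^{1,q}$ for large $q$, so we may take $z\in C_c^\infty$. Let $Y_{lj}$ be an orthonormal basis of spherical harmonics, with $Y_{lj}$ of degree $l$. For $0<\operatorname{Re}s<d$, the unitary Fourier transform of $r^{-s}Y_{lj}$ is

$$(-i)^l\,2^{d/2-s}\,\frac{\Gamma(\frac{l+d-s}2)}{\Gamma(\frac{l+s}2)}\,|\xi|^{s-d}\,Y_{lj};$$

see [14, Ch. IV, Thm. 4.1]. Put $G(w)=\Gamma(\frac{w+1}2)/\Gamma(\frac w2)$. For $0<\operatorname{Re}s<d-1$, it follows that

$$D(r^{-s}Y_{lj})=m_l(s)\,r^{-s-1}Y_{lj},\qquad m_l(s)=2\,G(l+s)\,G(l+d-1-s).$$

Since $\alpha>0$, the function $r^\alpha z(r\omega)$ is Schwartz in $\log r$ and smooth in $\omega$. Hence

$$z=\sum_{l,j}\int c_{lj}(\tau)\,r^{-\alpha-i\tau}\,Y_{lj}\,d\tau,$$

with coefficients decaying rapidly in $(l,\tau)$. The Fourier transform of this expansion converges in $L^1_{\rm loc}$ with a polynomial bound, so $D$ can be applied termwise. Plancherel's theorem in $\log r$ gives

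$$\int|x|^{-\gamma}\,\bar z\,Dz\,dx=2\pi\sum_{l,j}\int m_l(\alpha+i\tau)\,|c_{lj}(\tau)|^2\,d\tau .$$

The classical identity $G'(w)/G(w)=\int_0^\infty e^{-wt}(1+e^{-t})^{-1}dt$ yields

$$\arg G(x+i\tau)=\int_0^\infty\frac{e^{-xt}}{1+e^{-t}}\,\frac{\sin\tau t}t\,dt\qquad(x>0).$$

Since $d-1-\alpha=\beta$, we obtain $\arg m_l(\alpha+i\tau)=\theta_l(\tau)$. The sector is a convex cone, so the lemma follows. ∎

**Lemma 6.** *The function $\Theta_d$ is continuous on $[0,d-1)$. We have $\Theta_d(d-2)=\arcsin\mu_d$, and (2) holds. Moreover,*

$$\Theta_d(\gamma)\le\tfrac12\arcsin\frac{\gamma}{d-2}\qquad\text{for } d\ge3,\ 0\le\gamma\le d-2. \tag{6}$$

*Proof.* Continuity follows from $|\partial_\gamma\theta_l|\le1/\alpha$.

Let $\mathsf s(\tau)=1/\cosh\pi\tau$. This is a probability density with characteristic function $1/\cosh(t/2)$. Also $\int_0^\infty e^{-xt}\,t^{-1}\sin\tau t\,dt=\arctan(\tau/x)$. For $\gamma\le d-2$, these facts give

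$$\theta_l=\frac12\,\mathsf s*\Big(\arctan\frac{\cdot}{l+\alpha-\frac12}-\arctan\frac{\cdot}{l+\beta-\frac12}\Big),$$

where a zero denominator is understood as a limit. Now (6) follows from

$$\sup_\tau\Big|\arctan\frac\tau x-\arctan\frac\tau y\Big|=\arcsin\frac{y-x}{y+x}\qquad(0\le x<y). \tag{7}$$

Take $\gamma=d-2$. Then $\theta_0=\vartheta_d$. For $l\geq 1$, the function $\theta_l$ is the convolution of $\theta_0$ with the probability density $l/(\pi(l^2+\tau^2))$. Hence $\Theta_d(d-2)=\sup|\vartheta_d|$. Furthermore,

$$\vartheta_d=\tfrac12\,\mathsf s*\arctan\frac{d-2}{\cdot}.$$

This function is continuous, odd, and vanishes at infinity, so its maximum modulus is attained and is less than $\pi/4$.

The density $\mathsf s$ is even and strictly decreasing on $(0,\infty)$. Convolution with it therefore preserves the class of odd functions that are positive on $(0,\infty)$. So $\vartheta_d(\tau)$ is strictly increasing in $d$ for $\tau>0$, starting from $\vartheta_2=0$. Letting $d\to\infty$ and then $\tau\to\infty$ gives the limit $\pi/4$.

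Finally, $(1-e^{-2t})/(2\cosh(t/2))=e^{-t/2}-e^{-3t/2}$. Thus $\vartheta_4(\tau)=\arctan2\tau-\arctan(2\tau/3)$, and (7) gives $\mu_4=1/2$. ∎

## 4. The monotonicity formula and global regularity

**Proposition 7.** *Let $0\le\gamma<d-1$ satisfy $\Theta_d(\gamma)<\pi/2$ and $\sin\Theta_d(\gamma)\le\mu$. Choose $k\ge0$ with $f'\ge-k$, and let $F(u)=\int_0^uf+\frac k2u^2$. For a strong solution $u$ and any $x_0\in\mathbb R^d$, put*

$$z=u_t+b_+Du,\qquad \varphi=|x-x_0|^{-\gamma},\qquad \mathcal E(t)=\int\varphi\,\big(\tfrac12|z|^2+F(u)\big)\,dx .$$

*Then $\mathcal E'\le k\int\varphi\,u\operatorname{Re}z\,dx$. In particular, $\mathcal E$ is nonincreasing when $f$ is nondecreasing and $k=0$.*

*Proof.* Equation (1) is the system

$$u_t+b_+Du=z,\qquad z_t+b_-Dz=-f(u). \tag{8}$$

Since $u$ is real, $u_t=\operatorname{Re}z-(\operatorname{Re}b_+)Du$. Therefore

$$\mathcal E'=-\operatorname{Re}\Big(b_-\int\varphi\,\bar z\,Dz\Big)-(\operatorname{Re}b_+)\int\varphi\,F'(u)\,Du+k\int\varphi\,u\operatorname{Re}z .$$

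We have $|\arg b_-|=\arccos\min(\mu,1)\le\pi/2-\Theta_d(\gamma)$. By Lemma 5, the first term is nonpositive.

For the second term, we first note that $P_s*\varphi\le\varphi$. This is clear if $\gamma=0$. If $\gamma>0$, homogeneity shows that $\varphi$ is a positive multiple of $\int_0^\infty P_t*|\cdot-x_0|^{-\gamma-1}\,dt$, and the claim follows from the semigroup property.

The function $F$ is convex and nonnegative. Convexity gives

$$F'(u)\,(P_s*u-u)\le P_s*F(u)-F(u).$$

The integral of the right side against $\varphi$ equals $\int(P_s*\varphi-\varphi)F(u)\le0$. Dividing by $s$ and letting $s\to0$ gives $\int\varphi\,F'(u)\,Du\ge0$. ∎

**Proof of Theorem 1.** By Lemma 6, Proposition 7 applies with

- some $\gamma>d-2$ in case (a);
- $\gamma=d-2$ in case (b);
- $\gamma=2\mu\sqrt{1-\mu^2}\,(d-2)$ in case (c), where we may assume $d\ge3$.

Suppose $T_*<\infty$. Constants below may depend on $T_*$ and the data. Take $k$ so large that $F(u)\ge u^2/2$. Then $\mathcal E'\le k\mathcal E$, and $\mathcal E(0)$ is bounded uniformly in $x_0$. Hence

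$$\sup_{t<T_*}\ \sup_{x_0}\int\frac{|z(t,x)|^2}{|x-x_0|^\gamma}\,dx<\infty .$$

Since $P_s(x)\le Cs^{\gamma-d}|x|^{-\gamma}$, the Cauchy–Schwarz inequality gives, for any $\sigma\ge d-\gamma$,

$$\|e^{-sb_\pm D}z(t)\|_\infty\le Cs^{-\sigma/2}\qquad(0<s\le T_*,\ t<T_*). \tag{9}$$

By (8),

$$u(t)=e^{-tb_+D}u_0+\int_0^te^{-sb_+D}z(t-s)\,ds. \tag{10}$$

In case (a) we can take $\sigma<2$. Then $u$ is bounded, which contradicts (5).

In cases (b) and (c), we can choose $\sigma\ge d-\gamma$ with $2<\sigma<2+4/(p-1)$, where $p>1$ is a growth exponent for $f$. For $T<T_*$, put

$$M=1+\sup_{t\le T}\|u(t)\|_\infty,\qquad \delta=M^{-2p/(\sigma+2)} .$$

Integrate the second equation in (8) from time $\max(t-\delta,0)$. With (9), this gives

$$\|z(t)\|_\infty\le C(\delta^{-\sigma/2}+\delta M^p)\le C\delta^{-\sigma/2}\qquad(t\le T).$$

In (10), use this bound for $s\le\delta$ and (9) for $s>\delta$. We find

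$$M\le C\delta^{1-\sigma/2}=CM^{p(\sigma-2)/(\sigma+2)} .$$

The exponent is less than one. So $M$ is bounded independently of $T$, again contradicting (5). ∎

**Proof of Corollary 4.** Almost surely, the randomized data lie in $H^{s,q}\times H^{s-1,q}$ for all $2\le q<\infty$; see [3, 15]. Fix $\beta\in(\max(0,-s),1/p)$. By Mikhlin's theorem and Sobolev embedding, the free solution is $O(t^{-\beta})$ in $L^2\cap L^\infty$ for $t\le1$.

Since $p\beta<1$, equation (4) is solved for short time by contraction in the norm $\sup_t t^\beta\|u(t)\|_{L^2\cap L^\infty}$. Uniqueness in $L^p_tL^\infty_x$ follows from Gronwall's inequality.

For $t>0$, split the integral in (4) at $t/2$. The free solution and the early part are smooth, and the late part gains one derivative as in Section 2. Applying this twice gives $(u,u_t)(t)\in\mathcal W^2\times\mathcal W^1$. Theorem 1 now applies. ∎

## 5. The self-similar profile

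Fix $0<\mu<1/\sqrt2$, and write

$$b=b_+=\mu+i\nu=e^{i\phi},\qquad \pi/4<\phi<\pi/2 .$$

In this section $n=(d-1)/2$ is large, and **constants are independent of $n$**. Radial functions are identified with functions of $r\ge0$. Note that $\kappa\asymp n^{-1/2}$.

For bounded real radial $g$, define

$$\mathcal Gg=\int_0^\infty(1+s)^{-a-2}\,K_s\Big[g\Big(\frac{\cdot}{1+s}\Big)\Big]\,ds .$$

It suffices to find a nonzero radial $U\in C_0$ with

$$U=-\mathcal Gf_0(U). \tag{11}$$

Indeed, $ap=a+2$, so by scaling $u_*(t,x)=(1-t)^{-a}U(x/(1-t))$ then satisfies $u_*(t)=-\int_{-\infty}^tK_{t-s}f_0(u_*(s))\,ds$. Splitting this integral at $s=0$ shows that $u_*$ solves (4) with data in $C_0\times C_0$.

### 5.1. Localization

Put

$$\chi(r)=\Big(1+\frac{b^2}{r^2}\Big)^{-n},\qquad r_*=(-\cos2\phi)^{-1/2},\qquad \Lambda=(\sin2\phi)^{-n},\qquad Y=2r_* .$$

For complex $v$,

$$|1+b^2v|=\big|v-(r_*^{-2}+i\sin2\phi)\big| . \tag{12}$$

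Thus $|\chi|$ increases from $0$ to $\Lambda$ on $(0,r_*]$, and decreases from $\Lambda$ to $1$ on $[r_*,\infty)$. Both $\Lambda$ and $|\chi(Y)|$ are exponentially large in $n$. Also

$$\frac{\chi'}{\chi}=n\Phi,\qquad \Phi(r)=\frac{2b^2}{r(r^2+b^2)},\qquad \Phi(r_*)=i\Omega,\qquad \Omega=\frac2{r_*^3\sin2\phi}>0. \tag{13}$$

Call a quantity *negligible* if it is $O(\Lambda n^{-N})$ for every $N$. We denote such quantities by $\mathcal N_n$.

**Lemma 8.** *We have $\|\mathcal Gg\|_\infty\le Cn\Lambda\|g\|_\infty$. If $g=0$ on $[0,Y]$, then $\|\mathcal Gg\|_\infty\le\mathcal N_n\|g\|_\infty$.*

*Proof.* With $g_s(x)=g(sx/(1+s))$, we have $K_s[g(\cdot/(1+s))](y)=s\,(K_1g_s)(y/s)$. If $g$ vanishes on $[0,Y]$, so does $g_s$. Since $s(1+s)^{-a-2}$ is integrable, it suffices to prove both bounds for $K_1$.

We have $K_t=-\nu^{-1}\operatorname{Im}(D^{-1}e^{-tbD})$. By (3),

$$K_1g(x)=-\frac\kappa\nu\int_0^\infty\operatorname{Im}\chi(\rho)\,M(\rho)\,d\rho,$$

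where $M(\rho)$ is the mean of $g$ over the sphere of radius $\rho$ about $x$. For $\rho\ge n$ we have $|\operatorname{Im}\chi(\rho)|\le Cn\rho^{-2}$. This proves the first bound.

For the second bound, insert a fixed smooth cutoff supported in $(r_*/2,3r_*/2)$ and equal to one near $r_*$. By (12), the error is at most $\mathcal N_n\|g\|_\infty$. If $|x|\le r_*/2$, then $M$ vanishes on the support of the cutoff.

Let $r=|x|\ge r_*/2$. Here we do not need the support condition, and by approximation we may take $g(y)=\tilde g(|y|^2)$ with $\tilde g$ smooth. Let $w(t)=c(1-t^2)^{n-1}$ be the probability density of one coordinate on $S^{d-1}$. Then

$$M(\rho)=\int_{-1}^1\tilde g(r^2+\rho^2+2r\rho t)\,w(t)\,dt .$$

On the first factor, $\partial_\rho$ acts as $(r^{-1}+t\rho^{-1})\partial_t$. The derivative $w^{(j)}$ is a sum of terms $O(n^k)\,t^{2k-j}(1-t^2)^{-k}w$ with $j/2\le k\le j$. Hence $\|w^{(j)}\|_{L^1}\le C_jn^{j/2}$ for large $n$. Integration by parts in $t$ now gives

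$$|M^{(j)}(\rho)|\le C_j\,n^{j/2}\|g\|_\infty$$

on the support of the cutoff. Finally, integrate by parts $N$ times in $\rho$, using $\chi=\chi'/(n\Phi)$. The result is $O(\Lambda n^{-N/2})\|g\|_\infty$. ∎

### 5.2. Reduction to rank two

With the same density $w$, define

$$h(r)=\int_{-1}^1\Big(1+\frac{irt}b\Big)^{-a}w(t)\,dt,$$

$$\ell(g)=\int_0^Y\psi(r)g(r)\,dr,\qquad \psi(r)=\frac\kappa\nu\int_0^1(1-\sigma)^{a-1}\chi(r/\sigma)\,d\sigma .$$

For real $r$ we have $|h|\le\mu^{-a}$, because $|b+irt|\ge\mu$. Also $|\psi|\le C\Lambda$.

**Lemma 9.** *On $[0,Y]$ we have $\big|\mathcal Gg+\operatorname{Im}(\ell(g)h)\big|\le\mathcal N_n\|g\|_\infty$.*

*Proof.* By Lemma 8 and bounded approximation almost everywhere, we may assume that $g$ is smooth, is supported in $[0,Y]$, and satisfies $\|g\|_\infty\le1$. Put $S(t,x)=(1-t)^{-a-2}g(x/(1-t))$ and

$$v(t)=\frac1\nu\int_0^\infty e^{-sbD}D^{-1}S(t-s)\,ds=(1-t)^{-a}\,W\Big(\frac{\cdot}{1-t}\Big).$$

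This integral and all its derivatives converge absolutely on the Fourier side, so $W$ is smooth. We have $\mathcal Gg=-\operatorname{Im}W$. Formula (3) and the substitution $\sigma=s/(1+s)$ give $W(0)=\ell(g)$.

Apply $\partial_t-bD$ to the equation $(\partial_t+bD)v=\nu^{-1}D^{-1}S$. This gives

$$v_{tt}+b^2\Delta v=\nu^{-1}(\partial_tD^{-1}S-bS).$$

Let $I=D^{-1}g$. By (3) with $\zeta=0$, we have $\|I\|_\infty\le\kappa Y$. The last equation becomes

$$(r^2+b^2)W''+\Big(\frac{2nb^2}r+(2a+2)r\Big)W'+a(a+1)W=\frac{rI'+(a+1)I-bg}{\nu}.$$

For each $\omega\in S^{d-1}$, the plane wave $(1-t+ix\cdot\omega/b)^{-a}$ is annihilated by $\partial_t^2+b^2\Delta$. Averaging over $\omega$ shows that $h$ solves the homogeneous ODE, with $h(0)=1$.

Set

$$V=W-\ell(g)h,\qquad Z=V'-\frac{rI}{\nu(r^2+b^2)} .$$

Then $V(0)=Z(0)=0$. By (13), on $(0,Y]$ we have

$$V'=Z+O(1),\qquad Z'=-\frac{\chi'}\chi\,Z+O(|V|+|Z|+n).$$

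Therefore $E=|V|+|Z|$ satisfies

$$E'\le\big(\max\{-(\log|\chi|)',0\}+C\big)E+Cn .$$

The integral of the maximum over $(0,Y)$ is $\log(\Lambda/|\chi(Y)|)$. Gronwall's inequality gives $E\le Cn\Lambda/|\chi(Y)|$, which is negligible. ∎

### 5.3. The contribution of a zero

For real $\rho$ near $r_*$, put

$$H_\rho(r)=\operatorname{Im}\big(\overline{h(\rho)}\,h(r)\big).$$

This function is uniformly bounded and vanishes at $r=\rho$.

The function $h$ is holomorphic in the strip $|\operatorname{Im}r|<\mu/2$. The density $w$ is even, with second moment $1/d$ and fourth moment $O(d^{-2})$. So, locally uniformly in the strip,

$$h(r)=1-\frac{a(a+1)}{4nb^2}\,r^2+O(n^{-2}).$$

Hence $H_\rho$ extends holomorphically in $r$, and

$$H_\rho(r)=\frac{c_1}n(r^2-\rho^2)+O(n^{-2}),\qquad c_1=\tfrac14\,a(a+1)\sin2\phi>0. \tag{14}$$

By Cauchy's estimates, on a fixed disc about $r_*$,

$$H_\rho(r)=\frac{r-\rho}n\,E_\rho(r),\qquad E_\rho(r)=c_1(r+\rho)+O(n^{-1}), \tag{15}$$

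with $E_\rho$ holomorphic.

**Lemma 10.** *Let $m=2p+a+\frac32$. There are $Q_n\in\mathbb C$ with $|Q_n|\asymp\Lambda n^{-m}$ such that*

$$\ell\big(f_0(H_{r_*+\xi/n})\big)=Q_n\big(e^{i\Omega\xi}+o(1)\big)\qquad(n\to\infty),$$

*uniformly for $\xi$ in bounded subsets of $\mathbb R$.*

*Proof. Step 1: the kernel $\psi$.* Substituting $\zeta=\sigma^2$ gives

$$\frac\nu\kappa\,\psi(r)=\frac12\int_0^1(1-\sqrt\zeta)^{a-1}\zeta^{-1/2}\Big(1+\frac{b^2\zeta}{r^2}\Big)^{-n}d\zeta .$$

The integrand is holomorphic in the fourth quadrant, where $\operatorname{Im}(b^2\zeta)>0$. Deform the path to the polygon $0\to-iY^2\to1-iY^2\to1$.

For $0<r\le Y$, (12) gives $|1+b^2\zeta/r^2|\ge1$ on the first two sides. On the third side write $\zeta=1-is$. There

$$1+\frac{b^2\zeta}{r^2}=\Big(1+\frac{b^2}{r^2}\Big)(1+sq(r)),\qquad q(r)=\frac{-ib^2}{r^2+b^2},\qquad \operatorname{Re}q(r)=\frac{r^2\sin2\phi}{|r^2+b^2|^2}>0 .$$

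Consequently $\frac\nu\kappa\psi=\chi\Sigma_n+O(1)$ on $(0,Y]$, where

$$\Sigma_n(r)=\frac i2\int_0^{Y^2}\big(1-\sqrt{1-is}\big)^{a-1}(1-is)^{-1/2}(1+sq(r))^{-n}\,ds .$$

The functions $\Sigma_n$ are uniformly bounded on $(0,Y]$.

Fix a small closed disc $|r-r_*|\le\delta$ on which $\operatorname{Re}q>0$, $\operatorname{Im}\Phi\ge\Omega/2$, and (15) holds. On this disc $\Sigma_n$ is holomorphic. Rescaling $s$ by $1/n$ gives the uniform limit

$$n^a\Sigma_n(r)\to(i/2)^a\,\Gamma(a)\,q(r)^{-a}\ne0. \tag{16}$$

*Step 2: the integral in $r$.* Let $\rho=r_*+\xi/n$. By (12) and (15), up to a negligible error,

$$\frac\nu\kappa\,\ell(f_0(H_\rho))=n^{-p}\int_{r_*-\delta}^{r_*+\delta}\chi\,\Sigma_n\,E_\rho^{\,p}\,f_0(r-\rho)\,dr .$$

The vertical segment above $\rho$ cuts the upper half-disc into two parts. Apply Cauchy's theorem in each part, continuing $f_0(r-\rho)$ as $c_+(r-\rho)^p$ on the right and as $-c_-(\rho-r)^p$ on the left.

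On the upper semicircle we have $\operatorname{Im}r^{-2}\le0$ and $r\ne r_*$. So (12) gives $|\chi|\le\Lambda e^{-cn}$ there, and the arcs are negligible. What remains is

$$iJ\,n^{-p}\int_0^{\delta'}s^p\,\big(\chi\,\Sigma_n\,E_\rho^{\,p}\big)(\rho+is)\,ds,\qquad J=c_+e^{i\pi p/2}+c_-e^{-i\pi p/2},$$

where $\delta'\to\delta$. The constant $J$ vanishes only if $c_+=c_-$ and $p$ is an odd integer. Thus $J\ne0$ by our assumption on $f_0$.

By (13),

$$|\chi(\rho+is)|\le\Lambda e^{-n\Omega s/2},\qquad \frac{\chi(\rho+is/n)}{\chi(r_*)}\to e^{i\Omega\xi-\Omega s}.$$

Rescale $s$ by $1/n$, and use (15), (16) and dominated convergence. The lemma follows with $Q_n=c_2\,\kappa\,\chi(r_*)\,n^{-2p-a-1}$, for a constant $c_2\ne0$. ∎

### 5.4. Proof of Theorem 2(i)

Choose $\varepsilon_n>0$ and $\xi_n\in[0,2\pi/\Omega)$ so that $\varepsilon_n^{p-1}Q_ne^{i\Omega\xi_n}=1$. Then

$$\Lambda\,\varepsilon_n^{p-1}\le Cn^m. \tag{17}$$

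Let $\mathcal C$ be the convex set of pairs $(\zeta,R)$, with $\zeta\in\mathbb C$ and $R$ continuous, real and radial, such that

$$|\zeta|\le1,\qquad \sup_{[0,Y]}|R|\le\varepsilon_nn^{-m-2},\qquad \|R\|_\infty\le\varepsilon_nn^{m+2}.$$

To each such pair associate

$$\varepsilon=\varepsilon_ne^{\operatorname{Re}\zeta/(p-1)},\qquad \rho=r_*+\frac{\xi_n+\Omega^{-1}\operatorname{Im}\zeta}n,\qquad U=\varepsilon H_\rho+R,\qquad g=f_0(U).$$

Then

$$\sup_{[0,Y]}|g|\le C\varepsilon_n^p,\qquad \|g\|_\infty\le C\varepsilon_n^p\,n^{p(m+2)}. \tag{18}$$

Since $|\psi|\le C\Lambda$, (17) gives

$$\big|\ell(g)-\varepsilon^p\,\ell(f_0(H_\rho))\big|\le C\Lambda\,\varepsilon_n^p\,n^{-m-2}\le C\varepsilon_nn^{-2}.$$

By Lemma 10, and because $h(\rho)\to1$, we can therefore write

$$\ell(g)=\varepsilon\,\overline{h(\rho)}\;e^{\zeta}\,\big(1+\mathfrak e(\zeta,R)\big),$$

where $\mathfrak e\to0$ uniformly on $\mathcal C$. Define a map $(\zeta,R)\mapsto(\tilde\zeta,\tilde R)$ by

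$$\tilde\zeta=-\log\big(1+\mathfrak e(\zeta,R)\big),\qquad \tilde R=-\mathcal Gg-\operatorname{Im}(\ell(g)h).$$

For large $n$ this map sends $\mathcal C$ into itself:

- We have $\tilde\zeta=o(1)$.
- By Lemma 9, (17) and (18), $\tilde R=O(\varepsilon_nn^{-N})$ on $[0,Y]$ for every $N$.
- Splitting $g$ at $r=Y$ and using both parts of Lemma 8 gives $\|\tilde R\|_\infty\le C\varepsilon_nn^{m+1}$.

Fix such an $n$, and give $\mathcal C$ the topology of locally uniform convergence. The functions $\tilde R$ are equicontinuous, since $\|\nabla K_s\|_{L^1}$ is finite and independent of $s$. So the image is relatively compact. The map is continuous by dominated convergence. By the Schauder–Tychonoff theorem it has a fixed point.

At the fixed point, $\ell(g)=\varepsilon\overline{h(\rho)}$. Hence $R=-\mathcal Gg-\varepsilon H_\rho$, which is (11). By (14), $U(0)\ne0$.

It remains to show that $L=\limsup_{r\to\infty}|U(r)|$ is zero. By dominated convergence, $\mathcal G$ maps bounded compactly supported functions into $C_0$. Applying Lemma 8 to the part of $g$ outside a large ball therefore gives $L\le\mathcal N_nL^p$. On the other hand, $L\le C\varepsilon_nn^{m+2}$. By (17), $\mathcal N_nL^{p-1}\le\frac12$ if $n$ was chosen large. Thus $L=0$. ∎

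## 6. Blow-up from smooth compactly supported data

We prove Theorem 2(ii). The dimension is now fixed, and constants may depend on it.

**The renormalization map.** Let $X$ be the space of radial pairs in $C_0\times C_0$, and let $\mathbf x_*=(u_*,\partial_tu_*)(0)\in X$. Let $\lambda\in(0,\frac12)$, to be chosen below. For a nonlinearity $\tilde f$ and data $\mathbf x\in X$ with solution $u$, put

$$\mathcal R(\mathbf x,\tilde f)=\Big(\lambda^au(1-\lambda,\lambda\,\cdot),\ \lambda^{a+1}u_t(1-\lambda,\lambda\,\cdot)\Big).$$

Self-similarity gives $\mathcal R(\mathbf x_*,f_0)=\mathbf x_*$.

Fix $M>\lambda^{-a}\|U\|_\infty$, and let $\tilde f$ range over the functions in $C^1([-M,M])$ that vanish at $0$. The map $(u,\tilde f)\mapsto\tilde f(u)$ is $C^1$ near $(u_*,f_0)$, with values in $C([0,1-\lambda];C_0)$. The linearization of (4) is a uniquely solvable Volterra equation. By the implicit function theorem, $\mathcal R$ is defined and $C^1$ near $(\mathbf x_*,f_0)$.

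**Its linearization.** Write $A=\partial_{\mathbf x}\mathcal R(\mathbf x_*,f_0)=A_0+A_1$, where $A_0$ comes from the free evolution. The free evolution is uniformly bounded on $X$ for times in $[\frac12,1]$. So $\|A_0\|\le C\lambda^a$, and we fix $\lambda$ with $\|A_0\|\le\frac12$.

The operator $A_1$ is a rescaling of

$$-\int_0^{1-\lambda}(K_t,\partial_tK_t)\big|_{t=1-\lambda-s}\,\big[f_0'(u_*(s))\,v(s)\big]\,ds,$$

where $v$ is the linearized solution. Multiplication by $f_0'(u_*(s))\in C_0$, followed by convolution with an $L^1$ kernel, is compact on $C_0$. These operators are uniformly bounded, and are norm-continuous in $s<1-\lambda$. Hence $A_1$ is compact.

It follows that the spectrum of $A$ in $\{|\zeta|>\frac12\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(\max(\frac12,\lambda^{a\eta}),1)$ so that there is no spectrum on $|\zeta|=\varrho$. Let $X=X_s\oplus X_u$ be the associated spectral splitting, with projections $\pi_s$ and $\pi_u$. Then $\dim X_u<\infty$.

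By approximating a basis of $X_u$, we find a finite-dimensional space $E$ of radial $C_c^\infty$ pairs with $X=X_s\oplus E$. Let $\Pi$ be the projection onto $X_s$ along $E$.

Let $\mathcal Z$ be the space of sequences $(v_j)_{j\ge0}$ in $X$ with finite norm $\sup_j\varrho^{-j}\|v_j\|$. For $(g_j)\in\mathcal Z$, the solutions in $\mathcal Z$ of $v_{j+1}-Av_j=g_j$ are exactly

$$v_j=A^j\xi+\sum_{i<j}A^{j-1-i}\pi_sg_i-\sum_{i\ge j}(A|_{X_u})^{j-1-i}\pi_ug_i,\qquad \xi\in X_s .$$

Prescribing $\Pi v_0$ determines $\xi$. Therefore

$$(v_j)\mapsto\big((v_{j+1}-Av_j),\ \Pi v_0\big) \tag{19}$$

is an isomorphism from $\mathcal Z$ onto $\mathcal Z\times X_s$.

**A convergent orbit with smooth initial point.** For $0<\tau\le1$, let $f_\tau(u)=\tau^{ap}f(\tau^{-a}u)$. The hypothesis on $f$ gives

$$\|f_\tau-f_0\|_{C^1([-M,M])}\le C\tau^{a\eta}.$$

For small $T>0$, put $\tau_j=T\lambda^j$ and

$$N_j(v)=\mathcal R(\mathbf x_*+v,f_{\tau_j})-\mathbf x_*-Av .$$

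Then $\|N_j(0)\|\le CT^{a\eta}\varrho^j$. The Lipschitz constants of the $N_j$ on $\{\|v\|\le\delta\}$ tend to zero as $\delta,T\to0$, uniformly in $j$.

Fix $\delta$ small. Then take $T$ sufficiently small, and take a radial $C_c^\infty$ pair $\mathbf y$ sufficiently close to $\mathbf x_*$. By (19) and the contraction principle in the $\delta$-ball of $\mathcal Z$, there is $(v_j)\in\mathcal Z$ with

$$v_{j+1}-Av_j=N_j(v_j),\qquad \Pi v_0=\Pi(\mathbf y-\mathbf x_*).$$

The points $\mathbf x_j=\mathbf x_*+v_j$ satisfy $\mathbf x_{j+1}=\mathcal R(\mathbf x_j,f_{\tau_j})$ and converge to $\mathbf x_*$. Moreover $\mathbf x_0\in\mathbf y+E$, so $\mathbf x_0$ is smooth and compactly supported.

**Conclusion.** Let $u^{(j)}$ be the solution on $[0,1-\lambda]$ with data $\mathbf x_j$ and nonlinearity $f_{\tau_j}$. Define

$$u\big(T-\tau_j+\tau_jt,\ \tau_jx\big)=\tau_j^{-a}\,u^{(j)}(t,x),\qquad 0\le t\le1-\lambda .$$

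Each piece solves (1) with nonlinearity $f$, and the Cauchy data of consecutive pieces match. Thus $u$ solves (1) on $[0,T)$ with radial $C_c^\infty$ data.

By continuous dependence, $u^{(j)}\to u_*$ uniformly on $[0,1-\lambda]\times\mathbb R^d$. This is the convergence asserted in Theorem 2(ii). Since $U\ne0$, the lifespan is exactly $T$. ∎

Corollary 3 follows from Theorem 1(a) and Theorem 2(ii). Take $c_\pm=1$ for the first two nonlinearities and $c_\pm=1\pm\varepsilon$ for the third.
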